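# Hilbert functions of vector valued Siegel modular forms of genus two and level (4,8)

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\Gamma=\Gamma_2[4,8]$ be Igusa's group, $v_\vartheta$ the theta multiplier system, and

$$\mathcal M_j=\bigoplus_r\mathcal M_j(r),\qquad \mathcal M_j(r)=[\Gamma,r/2,v_\vartheta^r,\mathrm{Sym}^j].$$

The ring $\mathcal M_0$ is generated by the ten thetanullwerte [Ig]. Freitag and Salvati Manni [FS] found generators and the Hilbert function of $\mathcal M_1$ by computer algebra.

We determine the Hilbert function of $\mathcal M_j$ **for every $j\ge1$ and in every weight**, and we show that $\mathcal M_j$ is generated in weights $r/2\le4$ (Theorem 10.1). We do not give minimal generators or relations for $j>1$.

Related modules were studied in [Wi, CGG]. Dimension formulas are known for principal congruence groups in weight $\ge5$ [Ts] and for level two in weight $\ge3$ [BC]. For weight 2 and level two, [CG1] gives a conjecture and partial results.

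The difficult weights are $2$ and $5/2$. In weight $5/2$ the dimension exceeds the Hilbert polynomial by a weighted count of elliptic newforms of weight $2j+4$ with vanishing central $L$-value. A closed formula requires deciding which of these values vanish. We do so in Proposition 9.1. It shows in particular that $L(f,k/2)\neq0$ for every cuspidal eigenform of level one and weight $k\equiv0\bmod 4$. Partial results on this question were obtained with Rankin–Cohen brackets in [TB] and by reduction mod 2 in [Pr].

We describe modular forms as polynomials with prescribed multiplicities at sixteen points of $\mathbb P^4$. This is a variant of the description by covariants in [CG2]. Modulo 2 these points are the intersection of four quadrics, and this gives upper bounds. Definite and indefinite theta series show that the bounds are attained. The differential equations of Sect. 3 are of the type studied by Ohyama and in [BZ]. The representations in Sect. 8 are those of Saito–Kurokawa type in [GI].

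Throughout, $j\ge1$ and $(a,b,\dots)=(1-y^a)(1-y^b)\cdots$ in denominators. There are no non-zero forms of type $\mathrm{Sym}^j\otimes\det^k$ with $k\le0$ [Fr].

## 1. Thetanullwerte and sixteen points

We regard $F\in\mathcal M_j(r)$ as a function $F(Z,z)$, homogeneous of degree $j$ in $z\in\mathbb C^2$. Let $o(p)\in\{0,1\}$ be the parity of a characteristic $p\in\mathbb F_2^4$, and $e(p)=(-1)^{o(p)}$. Let $\theta_p$ be the leading Taylor coefficient in $t$ of $\vartheta[p](Z,tz)$. Let $\partial$ be the derivative in $Z$ in the direction $z\,{}^tz$, times a constant fixed in Sect. 3. By the heat equation the other Taylor coefficients are multiples of the $\partial^n\theta_p$.

A *divisor* is a formal sum $\delta=\sum\delta_p[p]$ with all $\delta_p\in\mathbb Z$ or all $\delta_p\in\frac12+\mathbb Z$. We put $\theta^\delta=\prod\theta_p^{\delta_p}$, $o(\delta)=\sum\delta_po(p)$ and $\kappa=\frac12\sum[p]$. For an *effective* divisor $\mu=[p_1]+\dots+[p_r]$ put

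$$\Theta_\mu(P)=P(\partial/\partial t)\prod\vartheta[p_i](Z,t_iz)\big|_{t=0}.$$

The polynomial $P$ is always taken of parity $o(p_i)$ in the $i$-th variable, and symmetric in variables with equal characteristics. If $P$ is harmonic of degree $j$, then $\Theta_\mu(P)\in\mathcal M_j(r)$. These harmonic polynomials are counted by

$$y^{o(\mu)}(1-y^2)\prod_p\prod_{i=1}^{\mu_p}(1-y^{2i})^{-1}.\tag1$$

Let $n_1,\dots,n_6$ be the odd characteristics. To $p=n_a$ and to $p=n_a+n_b+n_c$ we attach the corresponding sum $\xi_p$ of unit vectors in $\mathbb C^6/\mathbb C(1,\dots,1)$. This gives sixteen points of $\mathbb P^4$. Those on $x_i=x_k$ form an affine hyperplane $\Pi_{ik}\subset\mathbb F_2^4$, which we also view as a divisor. With $\det(z,z')=1$, put

$$x_i=\mathrm{const}\cdot\frac{\theta_{n_i}(Z,z')}{\theta_{n_i}(Z,z)}\Big(\prod_{\rm odd}\theta_p\Big/\prod_{\rm even}\theta_p\Big)^{1/2}.$$

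The radicand is the level one form $\chi_{6,-2}$ [CG2]. Up to an affine transformation the $x_i$ are the branch points of the curve with period matrix $Z$. Rosenhain's formulas [FS, Lemma 5.1] become

$$x_i-x_k=\pm\theta^{\Pi_{ik}-\kappa}.\tag2$$

Polynomials in $x$ will always be polynomials in these differences, and $\Delta$ denotes the product of the differences. Two divisors are *equivalent* if they are congruent modulo the $\Pi_{ik}-\kappa$. These fifteen vectors are orthogonal of length 2, so there are $2^{14}$ classes in each degree.

**1.1 Lemma.** *The space $\mathcal M_j(r)$ is the direct sum, over representatives $\delta$ of the classes of degree $r$, of the spaces of functions $\theta^\delta G(x)$. Here $G\in\mathbb C[x,\Delta^{-1}]$ is homogeneous of degree $N=j-o(\delta)\equiv2\delta_p\bmod2$, and*

$$\mathrm{mult}_{\xi_p}G\ge N/2-\delta_p\quad\text{for all }p.$$

*The order of such a $G$ along $x_i=x_k$ is at least $-\delta(\Pi_{ik})/4$, with strict inequality for cusp forms.*

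*Proof.* The group $\Gamma_2[2]/\Gamma$ has order $2^{14}$. By Igusa's theorem the characters of the $\theta_p$ have no common kernel. So by (2) the classes correspond bijectively to its characters. Expanding $F$ in $\theta_{n_1},\theta_{n_2}$ and using Igusa's theorem again, we see that $F$ is a Laurent polynomial in the $\theta_p$. Its eigencomponents therefore have the form $\theta^\delta G$.

Along $\theta_p=0$ we have $x=\theta_p^{-1/2}(\mathrm{unit}\cdot\xi_p+O(\theta_p))$, and the direction of approach to $\xi_p$ is generic. For odd $p$ this direction records the moduli of the curve. For even $p$ it records the moduli of the two elliptic factors and $z_1/z_2$. Hence $G(x)$ has order $\mathrm{mult}_{\xi_p}G-N/2$.

For $Z_{22}\to i\infty$ the curve acquires a node, and $x$ tends to a generic point of some hyperplane $x_i=x_k$. Exactly the $\theta_p$ with $p\in\Pi_{ik}$ tend to zero, each like $(x_i-x_k)^{1/4}$. Koecher's principle gives the last assertion. ∎

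Let $L(\delta)$ be the graded module of these $G$ with coefficients in $\mathbb Z_{(2)}$. A bar denotes reduction mod 2. In each degree the dimension of $\bar L(\delta)$ is that of the corresponding space of modular forms.

## 2. Reduction modulo two

Complete $y_0=x_1+x_2+x_3-x_4-x_5-x_6$ to coordinates $y_0,\dots,y_4$ such that $\bar\xi_p=(1,p)$. These points are the complete intersection of the quadrics $q_i=y_i(y_i+y_0)$. Let $S=\mathbb F_2[q_1,\dots,q_4]$, with $\deg q_i=1$, and let $K$ be its quotient field. An element of $S$ divisible by $x_i-x_k$ is also divisible by $x_i-x_k+y_0$. Hence $K\cap\mathbb F_2[x,\Delta^{-1}]=S$.

Take indeterminates $t_1,\dots,t_4$ and put $t_p=\sum p_it_i$. Let $Y_i(T)=\lambda_iT^8+\cdots$ be the additive polynomial with $Y_i(t_p)=p_i$. Then $Y_i^2+Y_i=\lambda_i^2\prod(T+t_p)$. The identities $\sum Y_i(T)t_i^{2^m}=T^{2^m}$, $0\le m\le3$, show that the $t_i$ are algebraic over the $\lambda_i$. So the substitution

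$$y_i/y_0=Y_i(T),\qquad y_0^{-2}=\prod(T+t_p)$$

is injective on even rational functions. It parametrizes the generic fibre of $(q_1,\dots,q_4)$, a curve of degree 8. A function becomes independent of $T$ exactly if it lies in $K$.

Put $s=1/T$. For integral $\delta$ of degree $r$, put

$$\pi_\delta=\prod(1+t_ps)^{\delta_p}=1+a_1s+a_2s^2+\cdots.$$

Under the substitution an element of $\bar L(\delta)$ becomes $g/\pi_\delta$, where $g$ is a polynomial in $s$ with

$$\deg g\le r,\qquad g/\pi_\delta\in\mathbb F_2(t)[[s^4,s^6,s^7]].\tag3$$

The second condition says that $s,s^2,s^3,s^5,s^9$ do not occur. For a hyperplane $\Pi$ the series $\pi_\Pi$ is a unit of this ring. So the solutions of (3) and the pair $(a_1,a_2)$ depend only on the class. The pair runs through all $2^{14}$ pairs of a linear and a quadratic form, so it determines the class.

We call $\delta$ *admissible* if $1\le r\le3$, or if $r=4$ and $a_1\ne0$.

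**2.1 Lemma.** *(a) If $\delta$ is admissible and (3) has a non-zero solution, then $\delta$ is equivalent to a unique effective $\mu$, and $\bar L(\mu)\subset S$.*

*(b) If $r=5$ and (3) has two independent solutions, then $\delta$ is equivalent to $\kappa-\mu$ with $\mu$ effective.*

*Proof.* Let $r=4$ and $a_1=v\ne0$. A solution with $g(0)=0$ is a multiple of $s^4$, and the coefficient of $s^5$ in $g/\pi_\delta$ shows that it is zero. So solutions are unique up to a factor.

Translation by $p$ adds $vt_p$ to $a_2$, so solvability depends only on $a_2\bmod v$. This form is $0$, $a^2$, $a^2+ab+b^2$, $ab$ or $ab+c^2$, with $v,a,b,c$ independent. The first three come from effective divisors. The last two are represented by

$$\pi_\delta=\frac{d\cdot(1+cs)^2}{1+(a+b)s},\qquad d=(1+vs)(1+as)(1+bs),$$

where $c=0$ in the fourth case. Condition (3) is a square linear system, and it suffices to show that it is non-singular for $c=0$.

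Write $g/\pi_\delta=f_0+s^4f$. Then $df$ is a polynomial of degree $\le1$, so $f=f(0)(1+(v+a+b)s)/d$. Its coefficient at $s^5$ is $f(0)(v+a+b)^2(v+a)(v+b)(a+b)$, and it must vanish. Hence $f=0$ and then $g=0$.

For $r\le3$, add an effective $\nu$ to reach the previous case. Then $g\pi_\nu$ is a product of factors $1+t_ps$, and so is $g$. This proves (a).

In (b) translate so that $a_1=0$. Each $\delta-[p]$ has a non-zero solution, so $a_2$ contains no hyperbolic plane. Thus $a_2$ is $0$, $a^2$ or $a^2+ab+b^2$. These are the classes $\kappa-\mu$. ∎

## 3. Differential equations

Let $\mathcal O$ be the ring of even polynomials in $x$ over $\mathbb Z_{(2)}$. Put

$$u_p=\frac{\partial\log\theta_p}{1+2o(p)},\qquad u=u_0,\qquad \mathfrak d=\partial/2.$$

Under $\Gamma_2[2]$ each $u_p$ changes by $\gamma/2$, where $\gamma=\mathrm{const}\cdot{}^tz(CZ+D)^{-1}Cz$ and $\partial\gamma=-\gamma^2$. Hence $u$ is transcendental over $\mathbb C(x)$, and the following functions are invariant:

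$$u_p-u_{p'},\qquad Q_p=\mathfrak du_p-u_p^2,\qquad \mathfrak d_pG=\mathfrak dG-\deg(G)u_pG\quad(G\in\mathcal O).$$

Put $B_p=\frac12\mathfrak d_pQ_p$.

**3.1 Lemma.** *One can normalize $\partial$ so that the following hold.*

*(a) $u_p-u_{p'}\in\mathcal O$ is $\equiv2\bmod4$ at $\xi_p,\xi_{p'}$ and vanishes at the other fourteen points. Its reduction $w_{p+p'}$ defines an isomorphism $\mathbb F_2^4\to S_1$.*

*(b) $Q_p,B_p\in\mathcal O$. The form $\bar Q_p\in S_2$ has the symplectic form as polar form, and $\bar Q_p+\bar Q_{p'}=w_{p+p'}^2$. In symplectic coordinates, $\bar B_p=q_1q_2(q_1+q_2)+q_3q_4(q_3+q_4)$.*

*(c) $\mathfrak d$ preserves $\mathcal O[u]$, $\ \mathfrak d^2\equiv0\bmod2$, and $\mathfrak d^4u_p\equiv0\bmod8$.*

*Proof.* With $\Sigma=\sum x_l$ put

$$U_{n_a+n_b+n_c}=(x_a+x_b+x_c)(x_a+x_b+x_c-\Sigma),\qquad U_{n_i}=-x_i^2+\tfrac13\Big(\Sigma x_i+\sum x_l^2-\Sigma^2\Big).$$

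Then $U_p-U_{p'}\in\mathcal O$ vanishes at fourteen points and has the value $2$ or $-2/3$ at $\xi_p$. So these differences span all quadrics. By 1.1 they equal the $u_p-u_{p'}$ up to a common factor, which we normalize to 1. For a quadric $G$ with $\bar G\in S_1$, the sum $\sum\frac12G(\xi_p)\,p\in\mathbb F_2^4$ depends only on $\bar G$. It is inverse to $w$, and (a) follows.

From (2) we obtain the following formula, which can be checked at the sixteen points:

$$\partial\log(x_i-x_k)=4(x_i^2+x_ix_k+x_k^2)-2\Sigma(x_i+x_k)-\sum x_l^2+2(u_p-U_p).\tag4$$

Hence $\mathfrak d(\ell\ell')\equiv y_0\ell\ell'(\ell+\ell'+y_0)$ for linear forms $\ell,\ell'$. So $\mathfrak d$ and $\mathfrak d_p$ reduce to a constant multiple of $d/dT$. This kills $\bar L(4[p])$, which by (3) consists of functions $a+b(T+t_p)^{-4}$.

For $W=u_{p'}-u_p$ we have

$$Q_{p'}-Q_p=\mathfrak d_pW-W^2.\tag5$$

By 1.1, $Q_p$ is a quartic singular at the fifteen other points. No non-zero quartic is singular at all sixteen, so (5) determines $Q_p$, and $Q_p$ is rational. If it had an even denominator, then by (5) its primitive multiple would reduce to a non-zero $\mathrm{Sp}_4(\mathbb F_2)$-invariant in $S_2$. There is none.

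The polar form of $\bar Q_p$ is independent of $p$, hence invariant. If it were zero, exactly one $\bar Q_p$ would vanish. This is impossible, since no characteristic is invariant.

The operator $\mathfrak d_p$ maps $L(m[p])$ to $L((m+1)[p])$, and $Q_p\in L(2[p])$. Therefore $2^i$ divides $Q^{(i)}=\mathfrak d_p^iQ_p$ for $i\le3$. Omitting the index $p$, we have

$$\mathfrak d^2u=2(u^3+3uQ+B),$$
$$\mathfrak d^4u=24u^5+240u^3Q+120uQ^2+120u^2Q^{(1)}+24QQ^{(1)}+20uQ^{(2)}+Q^{(3)}.$$

This gives (c).

By (4), $(\mathfrak d_pG)(\xi_p)=\frac12c\deg(G)G(\xi_p)$, with $c=-5$ or $7/3$. By (5), $Q_p(\xi_p)$ and $B_p(\xi_p)$ are then $\equiv2\bmod4$. Since $\bar L(3[p])\subset S$, the polynomial $B_p$ cannot be divisible by 2. Finally, the stabilizer $\mathfrak S_5$ or $\mathfrak S_3\wr\mathfrak S_2$ of $p$ has only one non-zero invariant in $S_3$. ∎

Let $\mu$ be effective and admissible. Define $R_\mu=\mathbb F_2[\eta_1,\dots,\eta_{r-1}]\subset S$, where the $\eta_i$ are:

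- a basis of the span of the $w_{p+p'}$, for $p,p'$ in the support of $\mu$;
- $\bar Q_p$ if $\mu_p\ge2$;
- $\bar B_p$ if $\mu_p=3$.

By (b), the zero set of $d\eta=d\eta_1\wedge\dots\wedge d\eta_{r-1}$ has codimension $\ge2$ for $r=4$ and $\ge3$ for $r=3$.

**3.2 Proposition.** *The map $\Theta_\mu$ is injective. The integral elements $\Theta_\mu(P)/\theta^\mu$ with $P$ harmonic reduce onto $R_\mu$.*

*Proof.* Fix $p$, and put $m=\mu_p\le3$ and $c_n=\mathfrak d^{n-1}u_p/(n-1)!$. Define $\epsilon_i$ by $\prod_{i\le m}(1-\tau_iX)=1-2\sum\epsilon_iX^i$. Waring's formula gives

$$\prod_{i\le m}\frac{e^{\tau_i\mathfrak d}\theta_p}{\theta_p}=\exp\Big((1+2o(p))\sum_{b\ne0}2^{|b|-1}(|b|-1)!\;c_{b_1+2b_2+3b_3}\frac{\epsilon^b}{b!}\Big).$$

By 3.1(c), $c_1,\dots,c_4$ are integral, and $\lfloor(n-1)/2\rfloor!\,c_n$ is even for $n\ge5$. The number $2^{|b|-1}(|b|-1)!$ has the same 2-adic order as $(2|b|-1)!$. So in the exponent the coefficients of the $\epsilon^b/b!$ with $|b|\ge2$ are even.

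Consequently the coefficient of $\epsilon^b/b!$ on the left is $\equiv c_1^{b_1}c_2^{b_2}c_3^{b_3}$. Taking products over $p$, we obtain a basis of the space of all $P$ whose images reduce to a basis of $R_\mu[u]$. Harmonic $P$ give elements free of $u$. By (1) they are as numerous as the monomials of $R_\mu$. ∎

## 4. A residue formula

Let $W_i=u_{p_i}-u_0$, where $p_1,\dots,p_4$ is the standard basis, and let $w_i=\bar W_i$. Let $\mathrm C$ be the Cartier operator. Let $Z_\infty$ be the space of 3-forms $\omega$ over $K$ such that $\omega,\mathrm C\omega,\mathrm C^2\omega,\dots$ are all closed.

**4.1 Lemma.** *For $G\in L(\kappa)$ there is a unique expression $\bar G=\sum_{i=0}^4y_if_i$ with $f_i\in K$, and*

$$\omega_G=\sum_{i=1}^4f_i\,dw_1\wedge\cdots\widehat{dw_i}\cdots\wedge dw_4\in Z_\infty.$$

*Proof.* Multiply $G$ by the $2^M$-th power of $\prod(x_i-x_k)(x_i-x_k+y_0)$, with $M$ large. This does not affect the closedness of the first $M$ iterates.

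Now $G$ is a polynomial of some degree $2n+1$, and modulo $2^{M+1}$ it has multiplicity $\ge n$ at every $\xi_p$. Since the points form a complete intersection, $\bar G\in(q_1,\dots,q_4)^n$. This gives the $f_i$. They are unique because $1,Y_1,\dots,Y_4$ are linearly independent.

Let $\alpha\in\mathbb Z_{>0}^4$ with $|\alpha|=n+3$. Let $2^m$ be the largest power of 2 dividing $\alpha$, and assume $m<M$. Write $\alpha'=\alpha-(1,1,1,1)$, and let $1_i$ be the $i$-th unit vector. We must show

$$\sum_i2^{-m}\alpha_i\cdot\big(\text{coefficient of }w^{\alpha'+1_i}\text{ in }f_i\big)=0.\tag6$$

Set $y_0=1$. The $W_i$ have sixteen simple common zeros, one congruent to each $\xi_p$, and none at infinity. By the Euler–Jacobi theorem the residues of $G\,dy/W^\alpha$ have sum zero.

Near $\xi_p$ write $W(\xi_p)=2b$ and $G\,dy=\sum g_\nu(W-2b)^\nu dW$, with $g_\nu\in\mathbb Z_2$. The residue is

$$\sum_{\epsilon\ge0}g_{\alpha'+\epsilon}\prod_i\binom{\alpha_i-1+\epsilon_i}{\epsilon_i}(-2b_i)^{\epsilon_i}.$$

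We have $\binom{a-1+e}{e}=\frac ae\binom{a-1+e}{e-1}$. Hence modulo $2^{m+2}$ the residue equals

$$\sum_i2\alpha_i\big(b_ig_{\alpha'+1_i}+(\alpha_i+1)b_i^2g_{\alpha'+2\cdot1_i}\big).$$

Modulo 2 we have $dy=dW$ and $y_l=y_l(\xi_p)+q_l+q_l^2+\cdots$. So the terms of degree $n$ of $\bar G$ are $f_0+\sum y_l(\xi_p)f_l$, and those of degree $n+1$ do not depend on $p$. By 3.1(a), $b_i$ is odd exactly for $p=0$ and $p=p_i$. Summing over $p$ gives (6). ∎

## 5. The weights up to two

**5.1 Proposition.** *If $\mu$ is effective and admissible, then $\bar L(\mu)=R_\mu$.*

*Proof.* Let $r=4$ and $R=R_\mu$. There is an effective $\mu'\sim\kappa-\mu$ with $R_{\mu'}=R$: choose $\mu+\mu'$ to be a hyperplane, twice a plane, or four times a line. Write $\theta^{\mu+\mu'}=\theta^\kappa G_0$. Then $\omega_0=\omega_{G_0}$ is non-zero, since $\bar G_0$ does not vanish along $y_0=0$.

By 3.2 and 4.1 we have $fR\,\omega_0\subset Z_\infty$ for all $f\in\bar L(\mu)$. Taking $f=1$ gives $d\eta_i\wedge\omega_0=0$, so $\omega_0=\rho\,d\eta$ with $\rho\in K$.

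Let $N=\{g\in K:gR\,d\eta\subset Z_\infty\}$. For $g\in N$ we have $dg\wedge d\eta=0$. Hence

$$g=\sum_{\epsilon\in\{0,1\}^3}g_\epsilon^2\eta^\epsilon,\qquad \mathrm C(g\eta^{1-\epsilon}d\eta)=g_\epsilon\,d\eta,$$

and $g_\epsilon\in N$. It follows that $N$ is the field $\bigcap_mK^{2^m}(\eta)$. It contains $\rho$ and $f\rho$, hence $f$.

Since $f\in S$ and the coefficients of $d\eta$ are coprime, the $f_\epsilon$ lie in $S$. Induction on the degree gives $f\in R$.

For $r\le3$ we add points outside the affine span of the support. By descending induction, $\bar L(\mu)\subset R_\mu[w]\cap R_\mu[w']=R_\mu$, where $w,w'\in S_1$ are algebraically independent over $R_\mu$. ∎

The remaining classes of degree 4 have $a_1=0$. They give the forms for $\Gamma_2[4]$.

**5.2 Proposition.** *The dimension of $[\Gamma_2[4],2,\mathrm{Sym}^j]$ is the coefficient of $y^j$ in*

$$H'=\frac{N(y)}{(4,6,8)}+\frac{y^{12}}{(6,8,12)},$$

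*where $N(y)$ has the coefficients $50,40,90,100,150,140,180,160,135,120,90,60,30,20$ in ascending order.*

*Proof.* Let $\mathcal S$ be the Schwartz space of $\mathbb Q_2^{4\times2}$, and let $\mathcal H_j$ be the space of harmonic polynomials of degree $j$ in four variables. Let $W=W(F_4)\subset O_4(\mathbb Z[\frac12])$. The theta series

$$\sum_{X\in\mathbb Z[1/2]^{4\times2}}\phi(X)P(Xz)e^{\pi i\,\mathrm{tr}({}^tXXZ)}$$

define a $\Gamma_2$-map $\Theta$ from $(\mathcal S\otimes\mathcal H_j)^W$ to the forms of 2-power level. It is compatible with the operator $\tau$ given by $Z\mapsto Z/2$, normalized as a slash operator of $\mathrm{Sp}_4(\mathbb R)$. On the source, $\tau$ acts through multiplication of $X$ by the quaternion $1+i$.

*Step 1. $\Theta$ is bijective on the $\Gamma$-invariants on which $\Gamma_2[4]$ acts by a non-trivial character.*

Surjectivity follows from 2.1, 3.2 and 5.1. The fifteen characters are conjugate, so we take that of $\theta_{(1,0,0,0)}$. Apply the upper and lower unipotent elements of $\Gamma_2[4]$. They show that $\phi$ is periodic under $(2D_4^*)^2$ and supported on $\frac12(D_4^*\setminus D_4)\times\frac12D_4$.

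The group $W$ permutes the three cosets in $D_4^*\setminus D_4$, and one of them lies in $\mathbb Z^4$. So the source is spanned by averages of the data defining the $\Theta_\mu(P)$. Injectivity now follows from 3.2.

*Step 2. $\Theta$ is bijective on all $\Gamma$-invariants.*

Let $U$ be the space of $\Gamma$-invariants of the kernel or of the cokernel. By Step 1, $\Gamma_2[4]$ acts trivially on $U$. Let $F\in U$ be an eigenvector of $\Gamma_2[2]$. On the squares of transvections its character defines a quadratic form on $\mathbb F_2^4$.

If this form is non-zero, it is additive and non-zero on some Lagrangian plane. After conjugation, $F$ is then invariant under $Z\mapsto Z+2B$ for all integral $B$ with even diagonal, but not for all integral $B$. So $\tau F$ is invariant under $\Gamma$ but not under $\Gamma_2[4]$, a contradiction.

Hence $\Gamma_2[2]$ acts trivially, and $\tau U=U$. It follows that integral translations act trivially, and so does $\Gamma_2$. Since $Z\mapsto-Z^{-1}$ conjugates $\tau$ into $\tau^{-1}$, we get $\tau^2=1$ on $U$.

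For the kernel this forces $U=0$, as one sees from the supports.

For the cokernel, $U$ is a quotient of the space of forms of level one. These are cusp forms, because $F(\mathrm{diag}(Z_{11},Z_{22}),(1,0))$ has weight 2 and level one in $Z_{22}$. If $U\ne0$, the operator which averages $\tau F$ over $\Gamma_2$ has a cuspidal eigenform with eigenvalue $\pm1$. If its invariant norm is maximal at $Z_0$, then it is maximal at all $2^nZ_0$. This is impossible for a cusp form.

*Step 3.* The $\Gamma_2[4]$-invariants of $\mathcal S$ are the functions on $M^2$, where $M=\frac12D_4/2D_4^*$. One inclusion follows as in Step 1, and the $16^3$ products with $\sum p_i=0$ give the other. Molien's formula yields

$$H'=\frac{1-y^2}{1152}\sum_{g\in W}\frac{|M^g|^2}{\det(1-yg)}.$$

Summation over the 25 conjugacy classes of $W$ gives the stated function. ∎

## 6. The weights from three on

Let $X=\mathrm{Proj}\,\mathcal M_0$, and let $\pi:\tilde X\to X$ be a smooth toroidal compactification dominating Igusa's compactification $\tilde X_4$ of level 4. Denote the boundary by $D$ and the Hodge bundle by $E$. Put

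$$\mathcal F=\pi_*\mathrm{Sym}^jE,\qquad\mathcal C=\pi_*\mathrm{Sym}^jE(-D).$$

Then $\mathcal M_j(r)=H^0(\mathcal F(r))$, and $H^0(\mathcal C(r))$ is the space of cusp forms.

There are 240 boundary curves, each normalized by the Fermat quartic of $\Gamma_1[4,8]$. Siegel's operator $\Phi$ takes values in the cusp forms of weight $j+r/2$ on them. For large $r$ it is surjective, by Klingen's Eisenstein series. Hence $(\mathcal F/\mathcal C)(r)$ is the sum of the sheaves $\mathcal O(2j+r-3)$ on 240 plane quartics. It has no higher cohomology for $r\ge3$.

Let $p(r)$ be the Hilbert polynomial of the scalar cusp forms. Mumford's relation $c_1(E)^2=2c_2(E)$ and Riemann–Roch give $\chi(\mathcal C(r))=\sum_{a=0}^jp(r+j+i(2a-j))$. The Hilbert polynomial of $\mathcal M_1$ in [FS] therefore determines $p$:

$$p(r)=\tfrac{256}3(r-2)(r-3)(r-4)-320(r-3).$$

Thus $\chi(\mathcal F(r))$ equals

$$\chi(j,r)=\tfrac{64}3(j+1)(j+r-3)\big(4(r-4)(2j+r-2)-15\big)+480(4j+2r-7),\tag7$$

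and the first summand is $\chi(\mathcal C(r))$.

**6.1 Proposition.** *We have $H^1(\mathcal F(r))=0$ for $r\ge7$, $\ H^2(\mathcal F(r))=0$ for $r\ge5$, and $H^3(\mathcal F(r))=0$ for $r\ge4$. Moreover $h^1(\mathcal F(6))$ is $15$ if $j\equiv2\bmod4$, and $0$ otherwise.*

*Proof.* We use Saito's form of Kollár's theorem [Sa]. Tensor the canonical bundle with the last Hodge bundle of a polarized variation with unipotent monodromy. Then its direct images are torsion free, and their ample twists have no higher cohomology.

This applies to $\mathrm{Sym}^jE\otimes\det E^3(-D)$. So $\mathcal C(r)$ has the same cohomology as the corresponding bundle on $\tilde X$, and we obtain the assertions for $r\ge7$. The assertion on $H^3$ follows from Serre duality and [Fr]. Also $H^1(\mathcal F(r))$ is the image of $H^1(\mathrm{Sym}^jE(r)(-D))$ in $H^1(\mathrm{Sym}^jE(r))$.

*The case $r=6$.* Consider the cohomology of the $j$-th symmetric power of the standard local system. By [FC, VI.5.5],

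$$F^{j+3}H_c^{3+i}=H^i(\mathcal C(6)),$$

and $F^{j+2}H_c^2$ is the space of cusp forms in $\mathcal M_{j+2}(2)$. The analogous statements hold without supports.

We have $H^5_c=0$, since $H^1$ of an arithmetic group of rank two vanishes. The interior cohomology $H_!$ is pure. By duality and Hodge symmetry, $H^1(\mathcal F(6))=F^{j+3}H^4_!$ has the dimension of $F^{j+2}H^2_!$. This is the dimension of the space of cusp forms in $\mathcal M_{j+2}(2)$.

Let $\mu=[p]+[p']$. By 5.1 the reductions are the powers of $w_{p+p'}$ or of $\bar Q_p$. For a cusp form the reduction is divisible by all $x_i-x_k$ with $p,p'\notin\Pi_{ik}$. There are at least three of these, unless $p,p'$ are distinct and odd.

In these 15 remaining cases only one type of boundary curve matters. There the form restricts to a binary theta series with $P=\mathrm{Im}(t_1+it_2)^{j+2}$ and two odd characteristics. It vanishes by antisymmetry if $4\mid j+2$. Otherwise its first coefficient, a multiple of $P(1,1)$, is non-zero.

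*The case $r=5$.* Push forward to $\tilde X_4$ and take the eigensheaf with the character of $\theta_p$. Along the boundary, $\theta_p$ has order $0$ or $\frac12$. So multiplication by $\theta_p$ embeds the eigensheaf in $\Omega^3\otimes\mathrm{Sym}^{j+o(p)}E$, with the following cokernel.

- For even $p$ it is the restriction of this bundle to a disjoint union of products of modular curves. It is a sum of sheaves of cusp forms with both weights $\ge3$.
- For odd $p$ it is $\Omega^3\otimes\Lambda^{j+1}$, where $\Lambda$ is the quotient of $E$ by the line of the gradient. This is the cotangent line at a Weierstrass point. Its square comes from a $\psi$-class of $\overline M_{0,6}$, so it is nef and big.

In both cases the cokernel has no $H^1$, in the second by Kawamata–Viehweg. So the case $r=6$ gives $H^2(\mathcal C(5))=0$. ∎

## 7. Cusp forms of weight 5/2

**7.1 Lemma.** *Let $\mu$ be effective of degree 3 and $R=R_\mu$. Let $N_d$ be the space of polynomial 3-forms $\omega$ of degree $d+\deg\eta_1\eta_2$ with $R\omega\subset Z_\infty$, where $\deg dw_i=1$. Then $\dim N_d\le\dim(S/R)_d$.*

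*Proof.* Let $U\subset\mathrm{Spec}\,S$ be the set where $d\eta\ne0$. Its complement has codimension $\ge3$, so $H^1(U,\mathcal O_U)=0$. From $d\eta_i\wedge\omega=0$ we therefore get $\omega=\alpha\wedge d\eta$ with $\alpha$ polynomial. In particular $N_d=0$ for $d\le0$.

For $\epsilon\in\{0,1\}^2$ the form $\mathrm C(\eta^{1-\epsilon}\omega)$ lies in $N_{(d-\deg\eta^\epsilon)/2}$. Suppose that all four of these forms vanish. By Cartier's theorem, $\omega=dg\wedge d\eta$ locally on $U$. Here $g$ is unique modulo $S'=\bigoplus\eta^\epsilon S^2$, where $S^2$ is the ring of squares. Since $S'$ is free over $S^2$, we can take $g\in S$. Hence

$$\dim N_d\le\dim(S/S')_d+\sum_\epsilon\dim N_{(d-\deg\eta^\epsilon)/2}.$$

Since $R=\bigoplus\eta^\epsilon R^2$, the lemma follows by induction. ∎

**7.2 Proposition.** *$h^1(\mathcal C(5))$ is at most the coefficient of $y^j$ in*

$$\frac{350+810y+640y^2+180y^3+20y^4}{(2,2)}-\frac{30y+60y^2+60y^3+90y^4}{(2,4)}-\frac{6y^5+10y^8}{(4,6)}.\tag8$$

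*Proof.* We use the following divisors of degree 5. In 1–4 the points are distinct, and $G_0$ is a polynomial mod 2 with the multiplicities of 1.1.

1. $[p_1]+\dots+[p_5]$ for an affine basis (2688 cases). Here $G_0=1$.
2. $\kappa-[p_0]-[p_1]-[p_2]-[p_3]+[p_4]$, where $p_1,\dots,p_4$ form a plane (6720 cases). Here $G_0$ is the hyperplane through the five points.
3. $[p_1]+\dots+[p_6]-[p_0]$, where $p_1+\dots+p_6=0$ (4480 cases). Here $G_0$ is a quadric singular at $p_0$ and passing through the nine remaining points.
4. $\kappa-2[p_0]-[p_1]-[p_2]+[p_3]$ for a plane (1680 cases). Here $G_0$ is the product of the three hyperplanes containing the plane.
5. $\kappa-\mu$ with $\mu$ effective (816 cases).

All of them satisfy $1\le\delta(\Pi_{ik})\le4$. Equivalence changes these numbers by multiples of 4, so the list represents each of the $2^{14}$ classes once. By 1.1, cusp forms give polynomials $G$.

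In the cases 1–4 we have $\bar G\in KG_0$ by 2.1(b). No non-constant element of $S$ divides $G_0$, so $\bar G\in SG_0$. The sums of $y^{o(\delta)+\deg G_0}$ over the divisors of each type have the following coefficients.

| type | $1$ | $y$ | $y^2$ | $y^3$ | $y^4$ | $y^5$ | $y^6$ | $y^7$ | $y^8$ |
|---|---|---|---|---|---|---|---|---|---|
| 1 | 162 | 750 | 1140 | 540 | 90 | 6 | 0 | 0 | 0 |
| 2 | 60 | 540 | 1800 | 2520 | 1380 | 420 | 0 | 0 | 0 |
| 3 | 0 | 90 | 420 | 1140 | 1530 | 930 | 360 | 0 | 10 |
| 4 | 0 | 0 | 60 | 180 | 390 | 510 | 360 | 180 | 0 |

For this count one uses that $15,60,45,20$ planes contain $0,1,2,3$ odd points, and that a plane with $m$ odd points lies in $m$ of the $\Pi_{ik}$. Each row is to be divided by $(2,2,2,2)$.

In case 5 the map $\bar G\mapsto\omega_G$ is injective, since a non-zero $y_0f_0$ has too small multiplicity at the points of $\mu$. By 3.2 and 4.1 we have $R_\mu\omega_G\subset Z_\infty$. So 7.1 bounds the contribution by the sum of

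$$(20y^{-1}+150+270y+120y^2)\Big(\tfrac1{(2,2,2,2)}-\tfrac1{(2,2)}\Big),$$
$$(30y+60y^2+60y^3+90y^4)\Big(\tfrac1{(2,2,2,2)}-\tfrac1{(2,4)}\Big),\qquad(6y^5+10y^8)\Big(\tfrac1{(2,2,2,2)}-\tfrac1{(4,6)}\Big).$$

By 6.1, $h^1(\mathcal C(5))=h^0(\mathcal C(5))-\chi(\mathcal C(5))$. Adding the five contributions and using (7) gives (8). ∎

## 8. Indefinite theta series

Let $V=\mathbb Q^3$ with the form $x_0^2+2x_1x_2$, so that $O(V)=\mathrm{PGL}_2\times\{\pm1\}$. Put $k=2j+4$. Let $\sigma$ run through the cuspidal automorphic representations of $O(V)$ with two properties:

- $\sigma$ is unramified at all odd primes;
- $\sigma_\infty$ is the discrete series of weight $k$, with $-1$ acting by $(-1)^j$.

Let $\Theta(\sigma)$ be the theta lift to the metaplectic group of genus two. By Rallis' tower property [Ra], its constant term along the Siegel parabolic vanishes. Its constant term along the Klingen parabolic has normalized exponent $-\frac12$. It is given by the Shintani lift of $\sigma$ to genus one, with the Schwartz function restricted to matrices whose second column is zero. The Shintani lift is cuspidal and holomorphic of weight $j+\frac52$. It is non-zero exactly if $L(\frac12,\sigma)\ne0$ [Wa].

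So $\Theta(\sigma)$ is square integrable, and it is cuspidal exactly if $L(\frac12,\sigma)=0$.

It is also non-zero. The Fourier coefficient belonging to the plane $x_0=0$ unfolds to a period of $f\in\sigma$ over the group $O(1)$ of the reflection in $x_0$. Take Kirillov functions which are invariant under this reflection, supported on $\mathbb Z_2^\times$ at 2 and near $\pm1$ at infinity. Then the period is $f(1)\neq0$.

By Howe duality [Ho, GT], $\Theta(\sigma)$ is therefore the irreducible representation $\bigotimes\theta(\sigma_v)$.

The component $\theta(\sigma_\infty)$ has infinitesimal character $(j+\frac32,\frac12)$. By the correspondence of harmonics of lowest degree [Ho], it contains the $K$-type $\mathrm{Sym}^{j+2}\otimes\det^{1/2}$. This type occurs in the $(0,1)$-forms with values in $\mathrm{Sym}^j\otimes\det^{5/2}$, and the Casimir eigenvalues agree.

Hence the vectors of $\theta(\sigma_2)$ which transform under $\Gamma$ by $v_\vartheta=v_\vartheta^5$ give a space $\mathcal Y_\sigma$ of square integrable harmonic $(0,1)$-forms. Let $\mathcal Y=\bigoplus\mathcal Y_\sigma$, and let $\mathcal Y_0$ be the part with $L(\frac12,\sigma)=0$.

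**8.1 Lemma.** *We have $h^1(\mathcal F(5))\ge\dim\mathcal Y_0$. The cokernel of $\Phi$ on $\mathcal M_j(5)$ has dimension $\ge\dim\mathcal Y/\mathcal Y_0$.*

*Proof.* Forms of rapid decrease and of moderate growth compute the cohomology of $\mathrm{Sym}^jE(5)(-D)$ and of $\mathrm{Sym}^jE(5)$ respectively [Ha]. A cuspidal harmonic form is orthogonal to the exact forms with a primitive of moderate growth. This gives the first claim.

Let $\psi\in\mathcal Y$ and $F\in\mathcal M_j(5)$. Only the highest weight of our $K$-type can occur in a Klingen constant term of $\psi$. This constant term is therefore a cusp form $g$ of weight $j+\frac52$, times a power of the height, times the differential normal to the boundary.

Apply Stokes' theorem to the closed form $F\cdot\bar*\psi$ on a truncation of $\mathbb H_2/\Gamma$. The only constant terms of $F$ and $\psi$ are these cuspidal ones, with exponents $\frac12$ and $-\frac12$. So the boundary integral tends to a non-zero multiple of the sum of the Petersson products $\langle\Phi F,g\rangle$. Hence the constant terms of $\mathcal Y$ are orthogonal to the image of $\Phi$. ∎

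Let $\mathcal S_{++},\mathcal S_{+-},\mathcal S_{--}$ be the spaces of cusp forms of weight $k$ for $\Gamma_0(2)$ on which the two parabolic generators act by the given signs. Let $a,b,c$ be their dimensions. An upper index $\pm$ refers to $(-1)^j$ times the Fricke involution, which is the sign of the functional equation. Let $s_1,s_4$ be the numbers of newforms of level 1 and 4.

The generating series $\sum(\cdot)\,y^j$ of $c^+,c^-,a^+,a^-$ are $1,y^2,y^2,y^4$, each divided by $(1,4)$. Those of $b,s_1,s_4$ are $y/(1,2)$, $y^4/(2,3)$, $y/(2,3)$.

A newform of level 1 occurs once in each of $\mathcal S_{++}^+,\mathcal S_{++}^-,\mathcal S_{+-}$. One of level 2 occurs once in $\mathcal S_{++}$ and once in $\mathcal S_{+-}$. Those of level 4 fill the rest of $\mathcal S_{+-}$, and those of level 8 span $\mathcal S_{--}$.

**8.2 Proposition.** *We have $h^1(\mathcal F(5))=\dim\mathcal Y_0$.*

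*Proof.* For $A,B\in\mathbb Z^{3\times2}$ consider the function $e^{\pi i\langle X,B\rangle}$ on $\frac12A+\mathbb Z^{3\times2}$, extended by zero. Up to a factor it depends only on the three rows $p,\alpha,\beta$ of $(A,B)\bmod2$. We call it $\phi_{p,\alpha,\beta}$.

In the orthogonal basis $(1,1,0),(1,0,-1),(1,1,-1)$ it is the coefficient function of

$$\vartheta[p+\beta]\;\vartheta[p+\alpha]\;\overline{\vartheta[p+\alpha+\beta]}.$$

So it transforms under $\Gamma$ by $v_\vartheta$. The reflections in $(1,0,0),(1,0,-1),(1,1,0)$ multiply it by $e(p),e(p+\alpha),e(p+\beta)$.

It is an eigenfunction of the Iwahori group $I\subset\mathrm{PGL}_2(\mathbb Q_2)$. The two root generators act by $e(p)e(p+\alpha)$ and $e(p)e(p+\beta)$. The torus acts by $\chi_{-4}^{\langle\alpha,\beta\rangle}$, and we call the case $\langle\alpha,\beta\rangle=1$ *twisted*. The element $-1$ acts by $e(p)(-1)^{\langle\alpha,\beta\rangle}$.

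Assume that this last sign is $(-1)^j$. Then the vectors of $\bigoplus\sigma_2$ with the same character form the corresponding space $\mathcal S_{\pm\pm}$, twisted by $\chi_{-4}$ in the twisted case.

The matrix coefficients of the Weil representation are integrable on $O(V_2)$. Therefore

$$\int_{O(V_2)}\langle g\phi,\phi'\rangle\,\overline{\langle gf,f'\rangle}\,dg$$

is a semidefinite invariant form, and it factors through $\theta(\sigma_2)$. We use it to prove linear independence.

In the mixed model $\mathcal S(\mathbb Q_2^2)\otimes\mathcal S(\mathbb Q_2^4)$ we have $\phi_{p,\alpha,\beta}=\phi_p\otimes\phi_{\alpha,\beta}$. The $\phi_p$ are orthogonal, and $\phi_{\alpha,\beta}$ is the character defined by $\beta$ on $\frac12\alpha+\mathbb Z_2^4$. The torus acts on the second factor by dilations. The swap $x_1\leftrightarrow x_2$ acts by Fourier transformation and exchanges $\alpha$ and $\beta$. Up to sign, these elements represent all double cosets of $I$.

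Comparing the supports of the functions and of their Fourier transforms, we find three mutually orthogonal contributions.

*(i) $\alpha,\beta\ne0$.* The matrix coefficients are supported on the normalizer of $I$. Each $(p,\{\alpha,\beta\})$ contributes its whole space $\mathcal S_{\pm\pm}$ if $\alpha\ne\beta$, and the plus part if $\alpha=\beta$. The numbers of such data with signs $++,\,+-,\,--$ are:

| | $\alpha\ne\beta$, untwisted | twisted | $\alpha=\beta$ |
|---|---|---|---|
| $j$ even | 180, 180, 90 | 60, 120, 180 | 90, 0, 60 |
| $j$ odd | 0, 180, 90 | 180, 360, 60 | 30, 0, 60 |

*(ii)* For fixed $p$ the sixteen $\phi_{p,\alpha,0}$ span a representation of $\mathrm{PGL}_2(\mathbb Z_2)$. It factors through $\mathfrak S_3$ and has character $(16,4e(p),1)$. Remove the three dimensional subrepresentation generated by $\phi_{p,0,0}$.

The orthogonal complement is $4\cdot\mathbf 1+4\,\mathrm{St}+\mathrm{sgn}$ for even $p$, and $4\,\mathrm{St}+5\,\mathrm{sgn}$ for odd $p$. It is supported on $\frac12\mathbb Z_2^4\setminus\mathbb Z_2^4$, so its matrix coefficients vanish outside $\pm\mathrm{PGL}_2(\mathbb Z_2)$. It contributes $4a+s_4$, respectively $4b+s_4$.

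*(iii)* For $\phi_{p,0,0}$ the form on $\mathcal S_{++}^+$ is given by the operator $\sum4^{-\ell(w)}T_w$, summed over the affine Weyl group. This operator has the inverse $(1+T_0/4)^{-1}+(1+T_1/4)^{-1}-1$. So the contribution is $a^+$.

In (ii) and (iii), $p$ runs through the ten even characteristics if $j$ is even, and through the six odd ones if $j$ is odd. Altogether

$$\dim\mathcal Y\ge\begin{cases}280a+300b+270c+100a^++60c^++10s_4,&j\text{ even},\\ 180a+564b+150c+36a^++60c^++6s_4,&j\text{ odd}.\end{cases}$$

By the generating series above, the right side equals the coefficient of $y^j$ in (8) for all $j\ge1$. The first values are $780,1280,1710,2200,2664,3150$.

Since $h^1(\mathcal C(5))=h^1(\mathcal F(5))+\dim\mathrm{coker}\,\Phi$, all inequalities in 7.2, in 8.1 and in this proof are equalities. ∎

## 9. Central values

**9.1 Proposition.** *Among the $\sigma$ with $\mathcal Y_\sigma\neq0$, the value $L(\frac12,\sigma)$ vanishes exactly for the following:*

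- *the newforms of level $1,2,4,8$ with sign $-1$;*
- *the twists by $\chi_{-4}$ of the newforms of level $1,2,4$, if $j$ is even;*
- *the twists by $\chi_{-4}$ of the newforms of level $8$, if $j$ is odd.*

*Proof.* For sign $-1$ the vanishing is clear. The listed twists are those contributed in (i) by planes $p+\{0,\alpha,\beta,\alpha+\beta\}$ with three odd points. Such a plane meets every $\Pi_{ik}$, because the complement of $\Pi_{ik}$ has only two odd points. So all constant terms of these non-zero lifts vanish, and $\Theta(\sigma)$ is cuspidal.

For the other $\sigma$ we work in genus one. Denote the even characteristics by $1,2,3$ and the odd one by $e$. For $\alpha,\beta\ne0$ put

$$\Psi=\vartheta_p(z_0)\cdot\frac{\vartheta_e'(0)\,\vartheta_{e+\alpha+\beta}(z+w)}{\vartheta_{e+\alpha}(z)\,\vartheta_{e+\beta}(w)}.$$

The second factor is Kronecker's function. Its Taylor coefficients are the Eisenstein series attached to $\phi_{\alpha,\beta}$ and $\phi_{\beta,\alpha}$, and their derivatives.

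Apply to $\Psi$ at the origin the differential operators which are harmonic for $V$. This gives the Rankin–Cohen brackets of $\theta_p$ with these Eisenstein series. Let $\mathcal B_n$ be the span of the brackets whose weight exceeds the lowest one by $2n$.

We use Rankin's method as in [KZ]. Let $g$ be a cusp form of half-integral weight. By unfolding [Ni], the Dirichlet series of its lift to $O(V)$ with kernel $\phi_{p,\alpha,\beta}$ is the Rankin convolution of $g$ with $\theta_p$. The Petersson products of $g$ with the brackets are multiples of its special values. So if $g$ is orthogonal to all Shintani lifts with this kernel, it is orthogonal to the brackets. Thus:

$$\textit{the cusp forms in }\mathcal B_n\textit{ are Shintani lifts with kernel }\phi_{p,\alpha,\beta}.\tag9$$

By the heat equation, the Taylor coefficients of $\Psi$ of the order belonging to $\mathcal B_n$ span a space of dimension at most $\sum_{i\le n}\dim\mathcal B_i$. We bound this dimension from below mod 2.

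In this proof put $u_p=\partial\log\theta_p$, so that $u_e=u_1+u_2+u_3$. The functions $u_1,u_2,u_3$ are algebraically independent. Halphen's equations are

$$\partial u_1=2(u_1u_2+u_1u_3-u_2u_3)$$

and its permutations. Hence $\frac12\partial u_i\equiv\mathfrak c:=u_1u_2+u_1u_3+u_2u_3\bmod2$, and $2^n$ divides $\partial^{n-1}u_i$ for $n\ge3$.

Scale the variables so that $\partial_z^2=\partial$ on theta functions, and divide each theta function by its leading coefficient. Consider power series whose derivatives at 0 lie in $\mathbb Z[u_1,u_2,u_3]$. On this ring $\partial_z^2$ is a derivation mod 2, and $\vartheta_p(z)$ is an eigenvector with eigenvalue $u_p$.

*The twisted case.* Take $\alpha=e+1$ and $\beta=e+2$. Then $\partial_{z_0}^2,\partial_z^2,\partial_w^2$ act on $\Psi$ mod 2 by $u_p$, $u_1+u_3$, $u_2+u_3$. These are independent, so $\sum_{i\le n}\dim\mathcal B_i\ge\binom{n+2}2$.

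Hence $\mathcal B_n$ is the whole space $\theta_p\theta_3^2M_{2n}(\Gamma_1[2])$, of dimension $n+1$. For $p=e,1,3$ its cusp forms have dimension $n+1,\,n,\,n-1$. These are the dimensions of $\mathcal S_{--}$ for $j=2n$, and of $\mathcal S_{+-},\mathcal S_{++}$ for $j=2n-1$. By (9) the Shintani lift is injective on the twists of these spaces.

*The case $\alpha=\beta=e+3$.* Let $\zeta=\frac12(\partial_z^2-\partial_w^2)$. Call a series *integral* if all operators in $\mathbb Z[\partial_z,\partial_w,\zeta]$ give integral values at 0. We have

$$\zeta(fg)=(\zeta f)g+f\zeta g+f_zg_z-f_wg_w.$$

So integral series form a ring, in which series with constant term 1 are units. On this ring $\zeta^2$ is a derivation mod 2.

The series $\vartheta_e(z+w)$ is integral and is killed by $\zeta$. By Halphen's equations, the value at 0 of $e^{s\partial_z^2+t\zeta}\,\vartheta_3(z)\vartheta_3(w)$ is integral as a divided power series. It is congruent mod 2 to

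$$\exp\big(u_3s+\mathfrak c\,(st+t^2/2)\big).\tag{10}$$

Hence $\vartheta_3(z)\vartheta_3(w)$ is integral, and $\zeta^2$ acts on it mod 2 by $\mathfrak c$. The same then holds for $\Psi$.

Put $\nabla_l=\partial_{z_0}^{2l+o(p)}$. Using the terms of order three for the second formula, we obtain

$$\nabla_l\,\partial_z^{2m+1}\zeta^{2i}\Psi(0)\equiv u_p^l(u_1+u_2)^m\mathfrak c^i,\qquad\nabla_l\,\partial_z\zeta^{2i+1}\Psi(0)\equiv u_p^lu_3\mathfrak c^i.$$

For $p=3$ and $p=e$ the first family is linearly independent. So

$$\sum_{i\le n}\dim\mathcal B_i\ge\sum_{i\le n}(\lfloor i/2\rfloor+1).$$

Here $\mathcal B_i\subset\theta_p\theta_1^2\theta_2^2M_{2i}(\Gamma_1[2])$ is cuspidal. The number $\lfloor i/2\rfloor+1$ equals $c^+$ for $j=2i$ and for $j=2i+1$. By (9) the Shintani lift is injective on $\mathcal S_{--}^+$.

For $p=1$ the two families together are linearly independent, since $u_3=(\mathfrak c+u_1u_2)/(u_1+u_2)$ mod 2. So

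$$\sum_{i\le n}\dim\mathcal B_i\ge\sum_{i\le n}(\lceil i/2\rceil+1).$$

Now the cusp forms have codimension $\le1$ in $\mathcal B_i$, and $\lceil i/2\rceil$ equals $a^+$ for $j=2i$. By (9) the lift is injective on $\mathcal S_{++}^+$ for even $j$. This covers level one.

*Levels 2 and 4, $j$ odd.* By Jacquet–Langlands, these newforms correspond to the harmonic polynomials of degree $j+1$ for $x_1^2+x_2^2+x_3^2$ which are even in each variable. The one dimensional representations of $\mathfrak S_3$ give level 2, and the two dimensional one gives level 4.

By (10), the Taylor coefficients of $\vartheta_1(z_0)\vartheta_3(z)\vartheta_3(w)$ yield all monomials in $u_1,u_3,\mathfrak c$ mod 2. So this definite theta lift is injective on the polynomials fixed by a transposition. A non-zero definite lift forces $L(\frac12,\sigma)\ne0$ [Wa].

This gives non-vanishing for all newforms of level 4, and for those of level 2 which belong to symmetric polynomials. The latter are $a^+-s_1$ in number, so they are all the newforms of level 2 with sign $+1$. ∎

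## 10. A structure theorem

**10.1 Theorem.** *Let $j\ge1$. The module $\mathcal M_j$ is generated over $\mathcal M_0$ in degrees $r\le8$, and in degrees $r\le7$ if $j\not\equiv2\bmod4$. It vanishes in degrees $r\le0$.*

*For $1\le r\le4$, $\ \dim\mathcal M_j(r)$ is the coefficient of $y^j$ in $H_r$, where*

$$H_1=10+6y,\qquad H_2=\frac{45+60y+15y^2}{(2)}+\frac{10+6y^2}{(4)},$$

$$H_3=\frac{120+270y+150y^2+20y^3}{(2,2)}+\frac{90+60y+60y^2+30y^3}{(2,4)}+\frac{10+6y^3}{(4,6)},$$

$$\begin{aligned}H_4={}&\frac{195+660y+630y^2+180y^3+15y^4}{(2,2,2)}+\frac{360+540y+420y^2+300y^3+60y^4}{(2,2,4)}\\&+\frac{90+60y+60y^3+30y^4}{(2,4,6)}+H',\end{aligned}$$

*with $H'$ as in 5.2. For $r\ge5$,*

$$\dim\mathcal M_j(r)=\tfrac{64}3(j+1)(j+r-3)\big(4(r-4)(2j+r-2)-15\big)+480(4j+2r-7)+h(j,r).$$

*Here $h(j,r)=0$ for $r\ge7$. The number $h(j,6)$ is $15$ for $j\equiv2\bmod4$, and $0$ otherwise. Finally,*

$$\sum_jh(j,5)\,y^j=\frac{60y+180y^2}{(2,2)}+\frac{90y^2+90y^3}{(2,4)}+\frac{190y^4+240y^7}{(2,6)}+\frac{204y^5+400y^8}{(4,6)}.$$

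*Proof.* The bounds for the generators follow from 6.1 by Castelnuovo–Mumford regularity. For $r\le4$ we sum (1) over the admissible effective divisors and use 2.1, 5.1 and 5.2.

For $r\ge5$, formula (7) and 6.1 give the dimension with $h(j,r)=h^1(\mathcal F(r))$. Only $r=5$ remains. By 8.2 we must add the contributions (i)–(iii) of the representations listed in 9.1.

The sign is $(-1)^j$ in level 1 and $-(-1)^j$ in level 4. In levels 2 and 8 there are $a^--s_1$ and $c^-$ newforms with sign $-1$. Hence

$$h(j,5)=\begin{cases}60a+120b+400(a^--s_1)+190s_4+90c^-,&j\text{ even},\\ 60c+240s_1+204(a^--s_1)+90c^-,&j\text{ odd}.\end{cases}$$

This is the stated series. ∎

For $j=1$ we recover the series

$$6t+60t^2+330t^3+1300t^4+4060t^5+9952t^6+\cdots$$

of [FS], from which only the Hilbert polynomial was taken as input. The coefficient $4060$ exceeds $\chi(1,5)=4000$ by 60. This excess comes from the twist by $\chi_{-4}$ of the newform of weight 6 and level 8.

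## References

[BC] Bergström, J., Cléry, F.: *Dimension formulas for spaces of vector-valued Siegel modular forms of degree two and level two*, arXiv:2309.04388

[BZ] Bertrand, D., Zudilin, W.: *On the transcendence degree of the differential field generated by Siegel modular forms*, arXiv:math/0006176

[CG1] Cléry, F., van der Geer, G.: *On vector-valued Siegel modular forms of degree 2 and weight (j,2)*, with appendices by G. Chenevier, arXiv:1709.01748

[CG2] Cléry, F., van der Geer, G.: *Tautological modular forms of level two and degree two*, arXiv:2605.13300

[CGG] Cléry, F., van der Geer, G., Grushevsky, S.: *Siegel modular forms of genus 2 and level 2*, arXiv:1306.6018

[FC] Faltings, G., Chai, C.-L.: *Degeneration of abelian varieties*, Springer (1990)

[Fr] Freitag, E.: *Ein Verschwindungssatz für automorphe Formen zur Siegelschen Modulgruppe*, Math. Z. **165** (1979)

[FS] Freitag, E., Salvati Manni, R.: *Basic vector valued Siegel modular forms of genus two*, arXiv:1312.6811

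[GI] Gan, W.T., Ichino, A.: *The automorphic discrete spectrum of Mp₄*, Int. Math. Res. Not. (2021)

[GT] Gan, W.T., Takeda, S.: *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. **29** (2016)

[Ha] Harris, M.: *Automorphic forms of ∂̄-cohomology type as coherent cohomology classes*, J. Differential Geom. **32** (1990)

[Ho] Howe, R.: *Transcending classical invariant theory*, J. Amer. Math. Soc. **2** (1989)

[Ig] Igusa, J.I.: *On Siegel modular forms of genus two (II)*, Amer. J. Math. **86** (1964)

[KZ] Kohnen, W., Zagier, D.: *Values of L-series of modular forms at the center of the critical strip*, Invent. Math. **64** (1981)

[Ni] Niwa, S.: *Modular forms of half integral weight and the integral of certain theta-functions*, Nagoya Math. J. **56** (1975)

[Pr] *Proportion of Hecke eigenforms with nonzero central L-values*, I and II, arXiv:2612.44066, arXiv:2612.44072

[Ra] Rallis, S.: *On the Howe duality conjecture*, Compositio Math. **51** (1984)

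[Sa] Saito, M.: *On Kollár's conjecture*, Proc. Sympos. Pure Math. **52** (1991)

[TB] Takloo-Bighash, R.: *Simultaneous nonvanishing of quadratic twists via Rankin–Cohen brackets*, arXiv:2609.19649

[Ts] Tsushima, R.: *An explicit dimension formula for the spaces of generalized automorphic forms with respect to Sp(2,Z)*, Proc. Japan Acad. **59** (1983)

[Wa] Waldspurger, J.-L.: *Correspondances de Shimura et quaternions*, Forum Math. **3** (1991)

[Wi] Wieber, T.: *Vector valued Siegel modular forms for Γ₂[2,4] and Sym²*, arXiv:1309.1766
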